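\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\sumprime}{\sideset{}{'}\sum}

\title[Simultaneous prime values of shifted forms]{Simultaneous prime values of shifted binary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of the Maynard--Tao theorem for quadratic polynomials in two variables. Given $e^{Cm}$ distinct shifted binary quadratic forms with no local obstruction, at least $m$ of them are simultaneously prime infinitely often. The forms need not be related to one another. It follows that Schinzel's Hypothesis~H holds for a positive proportion of all $m$-tuples of quadratic polynomials in two variables, and that the lattice points at which $x^2+y^2+1$ is prime contain infinitely many clusters of $m$ points and bounded diameter. The main step is a positive level of distribution, in the variables $(x,y)$, for a minorant of the prime values of one form. We include an application to integral Soddy sphere packings.
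\end{abstract}

\maketitle

\section{Introduction}

The following theorem carries the result of Maynard \cite{Maynard} and Tao on prime values of linear polynomials over to quadratic polynomials in two variables. We call $F\in\ZZ[x,y]$ a \emph{shifted form} if
\begin{equation}\label{eq:shifted}
F(v)=Q(v-v_0)+A,\qquad v=(x,y),
\end{equation}
where $Q$ is an integral binary quadratic form of non-zero discriminant, $v_0\in\QQ^2$, and $A$ is a non-zero rational number. Equivalently, $F=0$ is a non-singular conic other than a parabola, so a generic quadratic polynomial is of this kind. A tuple of shifted forms is \emph{admissible} if no two are proportional and no prime divides every value of their product on $\ZZ^2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $m\ge1$ and $k\ge e^{Cm}$, let $F_1,\dots,F_k$ be an admissible tuple of shifted forms, and let $\mathcal C\subseteq\RR^2$ be a non-empty open cone. Then for all large $X$,
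\[
\#\{v\in\ZZ^2\cap\mathcal C:\ |v|\le X,\ \text{at least $m$ of }|F_1(v)|,\dots,|F_k(v)|\text{ are prime}\}
\gg\frac{X^2}{(\log X)^{c}},
\]
where $c$ depends only on $k$.
\end{theorem}

Schinzel's Hypothesis~H predicts that $k=m$ suffices. We do not prove this. As in the linear case, the method does not identify which $m$ polynomials take prime values together.

The case of one polynomial is classical. Bredihin \cite{Bredihin} used Linnik's dispersion method \cite{Linnik} to show that $x^2+y^2+1$ represents infinitely many primes. Iwaniec \cite{Iwaniec72,Iwaniec74} settled the question for every quadratic polynomial depending essentially on two variables.

For several polynomials, the closest result is that of Castillo, Hall, Lemke Oliver, Pollack and Thompson \cite{CHLPT} on bounded gaps in number fields. In degree two it concerns translates of a single norm form, which have $A=0$ in \eqref{eq:shifted}. Fouvry and Iwaniec \cite{FI} showed that $x$ and $x^2+y^2$ are simultaneously prime infinitely often, and Green and Sawhney \cite{GS} did the same for $x$, $y$ and $x^2+4y^2$. These results use the factorization of the form over a quadratic field, whereas a shifted form is absolutely irreducible. We know of no earlier result giving infinitely many simultaneous prime values of unrelated shifted forms.

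\subsection{Methods}
To run the Maynard--Tao sieve, we must count prime values of $F_1(v)$ subject to conditions $d_j\mid F_j(v)$ whose moduli are as large as a power of $X$. These are conditions on the point $v$, and the value $F_1(v)$ does not determine them. So the Bombieri--Vinogradov theorem alone does not give the required level of distribution. A related difficulty was overcome by Blomer, Grimmelt, Li and Rydin Myerson \cite{BGLR}, who treated shifts of $x^2+y^2$ under the conditions $d_1\mid x$ and $d_2\mid y$. We need arbitrary forms and arbitrary residue classes, but a lower bound is enough for us.

We therefore replace the primes by a minorant. Minorants were used in the Maynard--Tao sieve by Baker and Irving \cite{BI}, among others. Ours comes from the simplest case of Harman's sieve \cite{Harman}; compare Duke, Friedlander and Iwaniec \cite{DFI}. For values of size $N$, it requires linear sums of level just above $N^{1/2}$, and bilinear sums with one factor as large as about $N^{1/5}$. We reach this range by the dispersion method and Kloosterman's form of the circle method \cite{Kloosterman}, applied to the equation $F(v_1)/s_1=F(v_2)/s_2$. Keeping the conditions $s_i\mid F(v_i)$ outside the circle method shortens the Farey dissection, and Weil's bound then suffices.

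\subsection{Bounded gaps and Hypothesis H}
Applied to translates of one polynomial, Theorem~\ref{thm:main} gives bounded gaps between the points at which it is prime.

\begin{theorem}\label{thm:gaps}
For every $m$ there is an integer $H=H(m)$ such that, for every shifted form $F$ with no fixed prime divisor, there are infinitely many $(x,y)\in\ZZ^2$ for which at least $m$ of
\[
|F(x+1,y)|,\ |F(x+2,y)|,\ \dots,\ |F(x+H,y)|
\]
are prime. In particular, this holds for $F=x^2+y^2+1$.
\end{theorem}

Since the forms in Theorem~\ref{thm:main} are unrelated, we can also vary all of their coefficients.

\begin{theorem}\label{thm:proportion}
Let $m\ge1$, and order the $m$-tuples of quadratic polynomials in $\ZZ[x,y]$ by the largest absolute value of a coefficient. For a positive proportion of tuples $(F_1,\dots,F_m)$, the points $v\in\ZZ^2$ at which $F_1(v),\dots,F_m(v)$ are all prime are Zariski dense in the plane.
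\end{theorem}

Skorobogatov and Sofos \cite{SS} proved, already in one variable, that almost all tuples with no local obstruction take simultaneous prime values at least once. Their averaging does not give infinitely many such values for any fixed tuple.

\subsection{Application to Soddy packings}
Four mutually tangent spheres in $\RR^3$ can be completed in exactly two ways to five mutually tangent spheres. Starting from five such spheres and repeatedly adding completions produces a \emph{Soddy packing}; see \cite{Kontorovich}. The packing is \emph{primitive integral} if its curvatures are integers with no common factor.

\begin{theorem}\label{thm:soddy}
Let $m\ge1$ and $\epsilon>0$. Every primitive integral Soddy packing contains infinitely many chains of $H(m)$ successively tangent spheres, with radii agreeing up to a factor $1+\epsilon$, in which at least $m$ spheres have prime curvature.
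\end{theorem}

\subsection{Paper structure}
Section~\ref{sec:inputs} estimates the complete exponential sums and states the known results that we use. In Section~\ref{sec:proof} we establish the level of distribution (Proposition~\ref{prop:level}) and deduce Theorem~\ref{thm:main}. Section~\ref{sec:local} checks the local conditions needed for Theorems~\ref{thm:gaps}--\ref{thm:soddy}.

\section{Exponential sums and sieve inputs}\label{sec:inputs}

We write $e(t)=e^{2\pi it}$, $\tau$ for the divisor function, and $\den(r)$ for the denominator of $r\in\QQ/\ZZ$. A star restricts a sum to reduced residues, and $\bar h$ is the inverse of $h$ to the modulus at hand. The mean value of a periodic function $f$ on $\ZZ^2$ is $\EE f$. Implied constants may depend on the forms, on fixed weight functions, and on the exponents $\epsilon$, $J$ and $K$. The value of $\epsilon>0$ may change from line to line. We use Weil's bound \cite[Corollary 11.12]{IK}:
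\begin{equation}\label{eq:weil}
\Big|\sumstar_{h\bmod q}e\Big(\frac{ah+b\bar h}{q}\Big)\Big|\le\tau(q)\,(a,b,q)^{1/2}q^{1/2}.
\end{equation}

Fix a shifted form $F$, and let $D$ be the discriminant of $Q$. Let $B$ be a positive even integer divisible by $D$, by the numerator and denominator of $A$, and by the denominators of the coordinates of $v_0$. For periodic $f$, $r\in\QQ/\ZZ$ and $\xi\in\QQ^2$, put
\[
G_f(r,\xi)=\EE\, f(v)\,e(rF(v)-\xi\cdot v).
\]
Suppose that $f=\prod_pf_p$, where the period of $f_p$ is a power of $p$. By the Chinese remainder theorem,
\begin{equation}\label{eq:crt}
G_f(r,\xi)=\prod_pG_{f_p}(r_p,\xi_p),
\end{equation}
where $r_p$ and $\xi_p$ are the $p$-primary components of $r$ and $\xi$ modulo $1$.

\begin{lemma}\label{lem:gauss}
Let $(h,q)=1$.
\begin{enumerate}
\item If $f$ is the characteristic function of a class in $(\ZZ/d\ZZ)^2$, then $|G_f(h/q,\xi)|\le(D,q)/q$. Moreover $G_f(h/q,\xi)=0$ unless $dq\xi\in\ZZ^2$.
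\item If $(q,B)=1$ and $u\in\ZZ^2$, then
\[
G_1\Big(\frac hq,\frac uq\Big)=\Big(\frac Dq\Big)\frac1q\,
e\Big(\frac{hA-u\cdot v_0+\bar hQ^*(u)}{q}\Big).
\]
Here $Q^*$ is a quadratic form over $\ZZ[1/B]$ depending only on $Q$, and the numerator is read modulo $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the vanishing follows from periodicity. Put $v=b+du$, where $b$ represents the class. Then $G_f$ is $d^{-2}$ times the mean of $e(hd^2Q(u)/q+L(u))$ for some affine function $L$. After one differencing, the squared modulus of this mean is at most the density of the $u$ with $d^2\nabla Q(u)\equiv0\pmod q$. Such $u$ satisfy $Dd^2u\equiv0\pmod q$. Hence $|G_f|\le d^{-2}(Dd^2,q)/q\le(D,q)/q$.

For (2), translate by $v_0$, complete the square, and use the Gauss sum
$\sum_{v\bmod q}e(hQ(v)/q)=(\frac Dq)q$.
\end{proof}

Let $f$ be the characteristic function of a class modulo $d$, and let $s$ be squarefree. Every solution $r\in\QQ/\ZZ$ of $sr=h/q$ has denominator $qt$ for some $t\mid s$. We define
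\[
T_{s,t}(h/q,\xi)=\frac1s\sum_{\substack{sr=h/q\\ \den(r)=qt}}G_f(r,\xi).
\]
This vanishes unless $dqt\,\xi\in\ZZ^2$.

\begin{lemma}\label{lem:kloosterman}
We have
\begin{equation}\label{eq:Tsingle}
T_{s,t}(h/q,\xi)\ll\frac{\tau(t)\,d^{1/2}(s,q)^{1/2}}{s\,q\,t^{1/2}}.
\end{equation}
Let $s_1\ne s_2$ be squarefree and let $t_i\mid s_i$. Write $q=q_0q_1$, where $q_1$ is the largest divisor of $q$ coprime to $Bds_1s_2$, and put
\[
\kappa(q)=q_0\,(s_1,s_2)^{1/2}(s_1-s_2,q_1)^{1/2}.
\]
Then, uniformly in $j\in\ZZ$ and $\xi_1,\xi_2\in\QQ^2$,
\begin{equation}\label{eq:Tdouble}
\sumstar_{h\bmod q}e\Big(\frac{j\bar h}q\Big)T_{s_1,t_1}(h/q,\xi_1)\overline{T_{s_2,t_2}(h/q,\xi_2)}
\ll\frac{(qs_1s_2)^\epsilon\,d\,\kappa(q)}{s_1s_2\,q^{3/2}(t_1t_2)^{1/2}}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:crt}, $sT_{s,t}$ is a product over primes $p$ of sums over $r_p$. Let $p^a$ be the exact power of $p$ in $q$. The sum at $p$ has at most one term if $p\nmid t$. If $p\mid t$, it has at most $p$ terms, each with denominator $p^{a+1}$. In both cases Lemma~\ref{lem:gauss}(1) bounds it by $(D,p^{a+1})p^{-a}$.

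If $p\mid t$ and $p\nmid Bdq$, we can do better. By Lemma~\ref{lem:gauss}(2), the sum at $p$ is zero or is, up to a factor of modulus $1/p$, a Kloosterman sum with first argument $A\not\equiv0\pmod p$. So it is at most $2p^{-1/2}$. Multiplying the local bounds gives \eqref{eq:Tsingle}.

For \eqref{eq:Tdouble}, factor the sum over $h$ into sums modulo $q_0$ and $q_1$. By Lemma~\ref{lem:gauss}(2), the sum modulo $q_1$ is zero or is, up to a factor of modulus $q_1^{-2}$, a Kloosterman sum whose first argument is a unit multiple of $\bar s_1-\bar s_2$. By \eqref{eq:weil} it is at most
\[
\tau(q_1)\,q_1^{-3/2}(s_1-s_2,q_1)^{1/2}.
\]
At all other primes we use the local bounds above, and we sum trivially modulo $q_0$. This contributes
\[
\ll\frac{\tau(t_1)\tau(t_2)\,d\,(s_1,q)^{1/2}(s_2,q)^{1/2}}{s_1s_2\,q_0\,(t_1t_2)^{1/2}}.
\]
The result follows because $(s_1,q)(s_2,q)\le q_0(s_1,s_2)$.
\end{proof}

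Let $\psi_z(n)$ be the characteristic function of the positive integers with no prime factor below $z$. Buchstab's function $\omega$ is the continuous function with $u\omega(u)=1$ on $[1,2]$ and $(u\omega(u))'=\omega(u-1)$ for $u>2$.

\begin{theorem}\label{thm:rough}\leavevmode
\begin{enumerate}
\item \textup{(Buchstab; see \cite[Chapter III.6]{Tenenbaum}.)} As $x\to\infty$, uniformly for $u=\log x/\log z$ in a compact subset of $(1,\infty)$,
\[
\sum_{n\le x}\psi_z(n)\sim\omega(u)\frac{x}{\log z}.
\]
\item \textup{(Wolke \cite{Wolke}.)} For every $J>0$, uniformly in $z\ge2$,
\[
\sum_{q\le x^{1/3}}\max_{y\le x}\max_{(c,q)=1}
\Big|\sum_{\substack{n\le y\\ n\equiv c\bmod q}}\psi_z(n)
-\frac1{\varphi(q)}\sum_{\substack{n\le y\\(n,q)=1}}\psi_z(n)\Big|
\ll\frac{x}{(\log x)^J}.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Proposition 4.3]{Maynard}}]\label{thm:maynard}
For all large $k$ there is a non-zero smooth real function $\Psi$, compactly supported in the simplex $\{t\in(0,\infty)^k:\sum t_j<1\}$, such that the integrals
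\[
\mathcal I_0=\int\Psi^2\,dt,\qquad
\mathcal I_j=\int\Big(\int\Psi\,dt_j\Big)^2\prod_{i\ne j}dt_i
\]
satisfy $\sum_{j=1}^k\mathcal I_j>(\log k-2\log\log k-2)\,\mathcal I_0$.
\end{theorem}

Maynard states this for Riemann integrable $\Psi$. The version above follows by approximation in $L^2$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Set-up}
Choose a closed disc in $\mathcal C\cap\{|v|<1\}$ on which none of the quadratic parts of the $F_j$ vanishes. After changing the signs of some $F_j$, we may assume that these quadratic parts are all positive there. Let $w\ge0$ be a smooth function supported on the disc, with $\int w=1$. Put $N=X^2$. There are constants $c_2>c_1>0$ such that, for large $X$,
\[
c_1N\le F_j(v)\le c_2N\qquad\text{whenever }w(v/X)\ne0.
\]
Our parameters are
\[
Y=N^{1/1000},\qquad z=N^{1/5}Y^{-4}=N^{0.196},\qquad Z=(c_2N)^{1/2},\qquad\delta=\frac1{25000}.
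\]
The minorant is
\begin{equation}\label{eq:rho}
\rho(n)=\psi_z(n)\Big(1-\sum_{\substack{z\le p\le Z\\ p\mid n}}1\Big)
=\psi_z(n)-\sum_{\substack{z\le p\le Z\\ p\mid n}}\psi_z(n/p).
\end{equation}
On $[c_1N,c_2N]$ it is bounded, equals $1$ at primes, and is at most $0$ at composite numbers.

Until Section~\ref{sec:many} we work with a single form $F=F_j$. Define $\Omega$ by requiring that
\[
\int_{\RR^2}\phi(F(u))\,w(u/X)\,du=\int_\RR\phi(t)\,\Omega(t)\,dt
\]
for all continuous $\phi$. We have $F(Xu)/N=Q(u)+O(1/X)$, together with all derivatives, and $\nabla Q\neq0$ on the support of $w$. Hence $\Omega$ is smooth and supported in $[c_1N,c_2N]$, with $\Omega^{(i)}\ll_iN^{-i}$ and $\int\Omega=N$. Set
\[
\cM=\sum_n\Omega(n)\rho(n).
\]

\begin{lemma}\label{lem:positive}
There is an absolute constant $c_0>1/10$ such that $\cM\sim c_0N/\log N$.
\end{lemma}

\begin{proof}
Put $u_0=1/0.196$. Theorem~\ref{thm:rough}(1), partial summation and Mertens' theorem give the asymptotic formula with
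\[
c_0=u_0\Big(\omega(u_0)-\int_{0.196}^{1/2}\omega\big(u_0(1-\alpha)\big)\frac{d\alpha}\alpha\Big).
\]
Every argument of $\omega$ here exceeds $5/2$. We claim that $0.555\le\omega(u)\le0.568$ for $u\ge5/2$.

On $[2,3]$ we have $\omega(u)=(1+\log(u-1))/u$. This lies in $[0.5,0.568]$, and it is at least $0.56$ on $[5/2,3]$. For $u\ge u'\ge2$,
\[
u\omega(u)=u'\omega(u')+\int_{u'-1}^{u-1}\omega(t)\,dt.
\]
Taking $u'=3$ gives the upper bound by induction. It also gives $\omega(u)\ge(1.693+(u-3)/2)/u\ge0.555$ on $[3,7/2]$. Taking $u'=7/2$ then gives the lower bound by induction.

Since $\log(0.5/0.196)<0.937$, we obtain $c_0\ge5.1\,(0.555-0.568\cdot0.937)>1/10$.
\end{proof}

A \emph{sieve condition} of squarefree modulus $d$ is a function $f=\prod_pf_p$ on $\ZZ^2$ of the following kind: $f_p=1$ for $p\nmid d$, and for $p\mid d$ the function $f_p$ is the characteristic function of a set of at most $2p$ classes in $(\ZZ/p\ZZ)^2$. We attach to it the density
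\[
\sigma(f)=\prod_p\Big(1-\frac1p\Big)^{-1}\EE\big(f_p\one_{p\nmid F}\big).
\]
The product converges, because $F$ has $p+O(1)$ zeros modulo $p$ when $p\nmid B$.

\begin{proposition}\label{prop:level}
Let $\nu=\sum_i\gamma_if_i$ be a finite linear combination of sieve conditions with moduli $d_i\le N^\delta$. Suppose that $\sum_{i:\,d_i=d}|\gamma_i|\ll\tau(d)^K$ for all $d$, where $K$ is fixed. Then for every $J>0$,
\[
\sum_{v\in\ZZ^2}\nu(v)\,\rho(F(v))\,w(v/X)=\cM\sum_i\gamma_i\,\sigma(f_i)+O\Big(\frac N{(\log N)^J}\Big).
\]
\end{proposition}

The proof occupies the next three subsections.

\subsection{Removing the small denominators}
For a periodic function $f$ on $\ZZ^2$, define
\[
a(n)=\sum_{F(v)=n}f(v)\,w(v/X),\qquad
b(n)=\Omega(n)\sum_{\den(r)\le Y}G_f(r,0)\,e(-rn),
\]
and put $\Delta=a-b$. These sequences are supported in $[c_1N,c_2N]$ and depend linearly on $f$. Until the end of Section~\ref{sec:bilinear}, $f$ is the characteristic function of one class modulo $d\le N^\delta$.

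We have $a(n)\ll N^\epsilon$, by the usual bound for representations of a non-zero integer by $Q$ with variables of size $O(X)$. Lemma~\ref{lem:gauss}(1) gives $b(n)\ll Y$. Thus
\begin{equation}\label{eq:sup}
\Delta(n)\ll Y.
\end{equation}

We shall study the sums
\[
U_s(\alpha)=\sum_\ell\Delta(s\ell)\,e(\ell\alpha)
\]
by means of the integrals
\[
I(\theta,\xi)=\int_{\RR^2}w(u/X)\,e(\theta F(u)+\xi\cdot u)\,du.
\]
The phase is a quadratic polynomial whose Hessian is $\theta$ times a fixed invertible matrix. So $I(\theta,\xi)\ll N/(1+|\theta|N)$, uniformly in $\xi$. Once $X|\xi|$ exceeds a suitable constant multiple of $1+|\theta|N$, integration by parts gives $I(\theta,\xi)\ll N(X|\xi|)^{-3}$. For every $\varrho>0$, the lattice $L^{-1}\ZZ^2$ has $O(\varrho^2L^2)$ non-zero points of length at most $\varrho$. Therefore
\begin{equation}\label{eq:dual}
I(\theta,0)\ll\frac N{1+|\theta|N},\qquad
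\sum_{0\ne\xi\in L^{-1}\ZZ^2}|I(\theta,\xi)|\ll L^2(1+|\theta|N).
\end{equation}

\begin{lemma}\label{lem:poisson}
Let $s$ be squarefree, $(h,q)=1$, $qs\le2N^{3/5}$ and $|\beta|\le1/(2qY)$. Then
\[
U_s(h/q+\beta)=\sum_{t\mid s}\ \sumprime_{\xi\in(dqt)^{-1}\ZZ^2}T_{s,t}(h/q,\xi)\,I(\beta/s,\xi)+O(N^{-10}),
\]
where the prime means that the term $\xi=0$ is omitted when $qt\le Y$.
\end{lemma}

\begin{proof}
Put $\theta=\beta/s$. By orthogonality,
\[
U_s(h/q+\beta)=\frac1s\sum_{sr=h/q}\ \sum_n\Delta(n)\,e((r+\theta)n).
\]
Poisson summation in $v$ gives
\[
\sum_na(n)\,e((r+\theta)n)=\sum_{\xi\in\QQ^2}G_f(r,\xi)\,I(\theta,\xi).
\]
The corresponding sum for $b$ is
\[
\sum_{\den(r')\le Y}G_f(r',0)\sum_n\Omega(n)\,e((r-r'+\theta)n).
\]
If $r'\ne r$, the distance from $r-r'+\theta$ to the nearest integer is at least $1/(2qsY)\gg N^{-2/3}$. The inner sum is then smaller than any fixed negative power of $N$. If $r'=r$, the inner sum equals $\int\Omega(t)e(\theta t)\,dt=I(\theta,0)$, with an error of the same kind. So $b$ cancels exactly the terms with $\xi=0$ and $\den(r)\le Y$.
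\end{proof}

\subsection{Linear and bilinear sums}\label{sec:bilinear}

\begin{lemma}\label{lem:typeI}
We have
\[
\sum_{s\le N^{3/5}}\mu^2(s)\Big|\sum_\ell\Delta(s\ell)\Big|\ll d^{5/2}N^{1+\epsilon}Y^{-1/2}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:poisson} with $q=1$ and $\beta=0$. By \eqref{eq:Tsingle} and \eqref{eq:dual},
\[
U_s(0)\ll\frac{N^\epsilon d^{1/2}}s\sum_{t\mid s}\frac{N\one_{t>Y}+d^2t^2}{t^{1/2}}
\ll N^\epsilon d^{5/2}\Big(\frac N{sY^{1/2}}+s^{1/2}\Big).
\]
Now sum over $s$.
\end{proof}

\begin{lemma}\label{lem:typeII}
Let $Y^3\le M\le N^{1/5}/Y$. Let $x_s$ and $y_\ell$ be complex numbers bounded by a fixed power of the divisor function, with $x_s$ supported on squarefree $s\in(M,2M]$. Then
\[
\sum_{s,\ell}x_s\,y_\ell\,\Delta(s\ell)\ll d^{5/2}N^{1+\epsilon}Y^{-1/4}.
\]
\end{lemma}

\begin{proof}
Let $P=\lfloor(N/M)^{1/2}\rfloor$, so that only $\ell\ll P^2$ contribute. By the Cauchy--Schwarz inequality,
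\begin{equation}\label{eq:cauchy}
\Big|\sum_{s,\ell}x_sy_\ell\Delta(s\ell)\Big|^2\ll N^\epsilon P^2\sum_{s_1,s_2}|V(s_1,s_2)|,
\end{equation}
where $s_1,s_2$ run over the squarefree integers in $(M,2M]$ and
\[
V(s_1,s_2)=\sum_\ell\Delta(s_1\ell)\overline{\Delta(s_2\ell)}
=\int_0^1U_{s_1}(\alpha)\overline{U_{s_2}(\alpha)}\,d\alpha.
\]
By \eqref{eq:sup}, the terms with $s_1=s_2$ sum to $O(MP^2Y^2)$, which is $O(M^2P^2/Y)$.

Let $s_1\ne s_2$, and dissect the circle by the Farey fractions of order $P$. The arc at $h/q$ consists of the points $h/q+\beta$ with
\[
-\frac1{q(q+q')}<\beta\le\frac1{q(q+q'')},
\]
where $q',q''\in(P-q,P]$ satisfy $q'\equiv\bar h$ and $q''\equiv-\bar h\pmod q$. In particular $|\beta|\le1/(qP)$. Since $P\ge2Y$ and $qs_i\le2N^{3/5}$, Lemma~\ref{lem:poisson} applies on every arc.

For fixed $q$ and $\beta$, the condition on $h$ says that $\bar h$ lies in an interval modulo $q$. The characteristic function of this condition is a linear combination of the functions $e(j\bar h/q)$, with coefficients of total size $O(\log2q)$. We may therefore sum over $h$ by \eqref{eq:Tdouble}, and then over $\xi_1$ and $\xi_2$ by \eqref{eq:dual}. There are $O(N^\epsilon)$ pairs $t_1,t_2$, and $N/s_i\asymp P^2$. Using $2|uv|\le|u|^2+|v|^2$ to separate the two factors, we find
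\[
V(s_1,s_2)\ll\frac{N^\epsilon d}{M^2}\sum_{q\le P}\frac{\kappa(q)}{q^{3/2}}\max_{1\le t\le2M}W(q,t),
\]
where
\[
W(q,t)=\frac1t\int_{|\beta|\le1/(qP)}
\Big(\frac{N^2\,\one_{qt>Y}}{(1+|\beta|P^2)^2}+(dqt)^4(1+|\beta|P^2)^2\Big)d\beta.
\]
For $1\le t\le2M$ we have
\[
W(q,t)\ll M^2P^2\min(1,q/Y)+d^4M^3qP.
\]

There are $O(N^\epsilon)$ integers $q_0\le P$ composed of primes dividing $Bds_1s_2$. Also $\sum_{n\le x}(s_1-s_2,n)^{1/2}\le\tau(|s_1-s_2|)\,x$. Hence
\[
\sum_{q\le x}\kappa(q)\ll N^\epsilon(s_1,s_2)^{1/2}x\qquad(x\le P).
\]
Partial summation now gives
\[
V(s_1,s_2)\ll N^\epsilon d^5(s_1,s_2)^{1/2}\big(P^2Y^{-1/2}+MP^{3/2}\big).
\]
The second term in the bracket is dominated by the first, since
\[
MP^{-1/2}\ll M^{5/4}N^{-1/4}\le Y^{-5/4}.
\]
Finally $\sum_{s_1,s_2}(s_1,s_2)^{1/2}\ll M^2$. So the right side of \eqref{eq:cauchy} is
\[
\ll N^\epsilon d^5M^2P^4Y^{-1/2}\ll d^5N^{2+\epsilon}Y^{-1/2}.\qedhere
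\]
\end{proof}

\begin{lemma}\label{lem:harman}
We have $\sum_n\Delta(n)\rho(n)\ll d^{5/2}N^{1+\epsilon}Y^{-1/4}$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the product of the primes below $z$. Put $\eta(1)=1$, $\eta(p)=-1$ for primes $p\in[z,Z]$, and $\eta(l)=0$ for all other $l$. Then
\[
\sum_n\Delta(n)\rho(n)=\sum_l\eta(l)\sum_{u\mid\Pi}\mu(u)\sum_{n'}\Delta(uln').
\]
When $u\le Y^3$, the moduli $ul$ are distinct, squarefree and at most $Y^3Z\le N^{3/5}$. Lemma~\ref{lem:typeI} covers these terms.

When $u>Y^3$, multiply the prime factors of $u$ in increasing order until the product first exceeds $Y^3$. This writes $u$ uniquely as $su'$, with
\[
s\mid\Pi,\qquad u'\mid\Pi,\qquad s/P^+(s)\le Y^3<s,\qquad P^+(s)<P^-(u').
\]
Here $P^+$ and $P^-$ denote the largest and smallest prime factors, and we set $P^-(1)=\lceil z\rceil$. In particular $Y^3<s\le Y^3z=N^{1/5}/Y$.

Only the last of the four conditions links $s$ and $u'$. Its characteristic function is
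\[
\int_0^1e\big(\theta P^-(u')\big)\,e\big(-\theta P^+(s)\big)\sum_{1\le j\le z}e(-j\theta)\,d\theta,
\]
and the sum over $j$ has $L^1$ norm $O(\log N)$. For fixed $\theta$, put $\ell=u'ln'$ and split the range of $s$ dyadically. Each resulting sum is covered by Lemma~\ref{lem:typeII}.
\end{proof}

\subsection{Level of distribution}

\begin{proof}[Proof of Proposition~\ref{prop:level}]
Write $a_i$ and $b_i$ for the sequences attached to $f_i$. The sum to be evaluated is $\sum_i\gamma_i\sum_na_i(n)\rho(n)$. Each $f_i$ is a sum of at most $d_i^2$ characteristic functions of classes. By Lemma~\ref{lem:harman}, replacing every $a_i$ by $b_i$ causes an error
\[
\ll N^{1+\epsilon}Y^{-1/4}\sum_{d\le N^\delta}d^{9/2}\ll N^{1+\epsilon+11\delta/2-1/4000}.
\]
This saves a power of $N$, since $11\delta/2=0.00022$.

It remains to treat $b$. Let $f$ be a sieve condition of modulus $d$. Let $\mathfrak c_q$ be Ramanujan's sum, and put
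\[
\Gamma_q(c)=\sumstar_{h\bmod q}G_f(h/q,0)\,e(-hc/q)=\EE\,f(v)\,\mathfrak c_q(F(v)-c).
\]
Since $Y<z$, the integers in the support of $\rho$ are coprime to every $q\le Y$. Hence
\begin{align}
\sum_nb(n)\rho(n)
&=\sum_{q\le Y}\ \sumstar_{c\bmod q}\Gamma_q(c)\sum_{n\equiv c\bmod q}\Omega(n)\rho(n)\notag\\
&=\cM\sum_{q\le Y}\frac{\mu(q)}{\varphi(q)}\Gamma_q(0)
+O\Big(\sum_{q\le Y}E(q)\sum_{c\bmod q}|\Gamma_q(c)|\Big),\label{eq:model}
\end{align}
where
\[
E(q)=\max_{(c,q)=1}\Big|\sum_{n\equiv c\bmod q}\Omega(n)\rho(n)-\frac{\cM}{\varphi(q)}\Big|.
\]
Apply Theorem~\ref{thm:rough}(2) and partial summation to each term on the right of \eqref{eq:rho}, with $x=c_2N$ or $x=c_2N/p$. Together with the trivial bound, this gives
\begin{equation}\label{eq:E}
\sum_{q\le Y}E(q)\ll\frac N{(\log N)^J},\qquad E(q)\ll\frac N{\varphi(q)}.
\end{equation}

\emph{The main term.} For $p\nmid Bd$, Lemma~\ref{lem:gauss}(2) gives $|\EE\,\mathfrak c_p(F)|=1/p$. So $|\Gamma_q(0)|\le(Bd)^2/q$ for squarefree $q$. We may thus extend the first sum in \eqref{eq:model} to all $q$, at a cost $O(d^2N^{1+\epsilon}/Y)$. This is negligible after summation over $i$. The completed sum is
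\[
\prod_p\EE\Big(f_p\Big(1-\frac{\mathfrak c_p(F)}{p-1}\Big)\Big)=\sigma(f).
\]

\emph{The error term.} The quantity $\sum_c|\Gamma_q(c)|$ is a product of local factors. Let $p^a$ be the exact power of $p$ in $q$, and recall that $\sum_{c\bmod p^a}|\mathfrak c_{p^a}(c)|\le2p^a$. There are five cases.
\begin{enumerate}
\item If $a=0$, the factor is $\EE f_p$. This is $1$ for $p\nmid d$, and at most $2/p$ for $p\mid d$.
\item If $a\ge1$ and $p\nmid Bd$, then by Lemma~\ref{lem:gauss}(2) the local version of $\Gamma_q(c)$ is $\pm p^{-a}\mathfrak c_{p^a}(A-c)$. The factor is at most $2$.
\item If $a=1$, $p\mid d$ and $p\nmid B$, the factor is at most $2p\,\EE f_p\le4$.
\item If $a\ge2$, $p\mid d$ and $p\nmid B$, the classes $v\not\equiv v_0\pmod p$ contribute nothing to $G_{f_p}(h/p^a,0)$, because $\nabla F\not\equiv0\pmod p$ on them. So $G_{f_p}(h/p^a,0)$ is either $0$ or $G_1(h/p^a,0)$, according to whether $f_p$ vanishes at $v_0$ modulo $p$. The factor is at most $2$.
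\item If $a\ge1$ and $p\mid B$, then $G_{f_p}(h/p^a,0)\ll p^{-a}$ by Lemma~\ref{lem:gauss}(1). By Parseval's identity and the Cauchy--Schwarz inequality, the factor is $O(p^{a/2})$.
\end{enumerate}
Let $q_B$ be the largest divisor of $q$ composed of primes dividing $B$. We have shown that
\[
\sum_{c\bmod q}|\Gamma_q(c)|\ll\tau(q)^2q_B^{1/2}\prod_{p\mid d,\ p\nmid q}\frac2p.
\]
Summing over $i$ with the weights $|\gamma_i|$, the total error from \eqref{eq:model} is
\[
\ll(\log N)^{K'}\sum_{q\le Y}\tau(q)^{K'}q_B^{1/2}E(q),
\]
where $K'$ depends only on $K$. By H\"older's inequality and \eqref{eq:E}, the last sum is
\[
\ll\Big(\frac N{(\log N)^J}\Big)^{1/3}
\Big(N\sum_{q\le Y}\frac{\tau(q)^{3K'/2}q_B^{3/4}}{\varphi(q)}\Big)^{2/3}.
\]
The inner sum is bounded by a power of $\log N$ depending only on $K$. As $J$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Passing from one form to many}\label{sec:many}
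We use the Maynard--Tao weights, and evaluate them by the Fourier method of \cite[Section 4]{Polymath}. Put $R=N^{\delta/2}$, and take $\Psi$ from Theorem~\ref{thm:maynard}. Let $g$ be a smooth, real, compactly supported function on $\RR^k$ such that
\[
g(t)=\int_{t_1}^\infty\!\cdots\int_{t_k}^\infty\Psi(u)\,du\qquad\text{for }t\in[0,\infty)^k.
\]
Define
\[
\nu(v)=\Big(\sum_{d_1\mid F_1(v),\,\dots,\,d_k\mid F_k(v)}\mu(d_1)\cdots\mu(d_k)\,
g\Big(\frac{\log d_1}{\log R},\dots,\frac{\log d_k}{\log R}\Big)\Big)^2.
\]
Only terms with $d_1\cdots d_k\le R$ occur. By admissibility no $F_j$ is the zero polynomial modulo a prime $p$, so each has at most $2p$ zeros modulo $p$. Expanding the square therefore writes $\nu$ as a combination of sieve conditions with bounded coefficients. Their moduli are at most $R^2=N^\delta$, and each modulus $d$ occurs at most $\tau(d)^{2k}$ times.

For all but finitely many $p$, the curves $F_j=0$ are distinct non-singular conics modulo $p$. Hence
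\begin{equation}\label{eq:conics}
\EE\,\one_{p\mid F_j}=\frac1p+O\Big(\frac1{p^2}\Big),\qquad
\EE\,\one_{p\mid F_i}\one_{p\mid F_j}\ll\frac1{p^2}\quad(i\ne j).
\end{equation}
It follows that the singular series
\[
\mathfrak S=\prod_p\Big(1-\frac1p\Big)^{-k}\EE\,\one_{p\nmid F_1\cdots F_k}
\]
converges absolutely. By admissibility it is positive. Put
\[
S_0=\sum_v\nu(v)\,w(v/X),\qquad S_j=\sum_v\nu(v)\,\rho(F_j(v))\,w(v/X)\quad(1\le j\le k).
\]

\begin{lemma}\label{lem:sums}
As $X\to\infty$,
\[
S_0=\frac{\mathfrak SN}{(\log R)^k}\big(\mathcal I_0+o(1)\big),\qquad
S_j=\frac{\mathfrak SN}{(\log R)^k}\Big(\frac{c_0\delta}2\,\mathcal I_j+o(1)\Big).
\]
\end{lemma}

\begin{proof}
Poisson summation, applied to each sieve condition, gives $S_0=N\,\EE\nu+O(1)$. By Fourier inversion there is a Schwartz function $\hat g$ with
\[
g(t)=\int_{\RR^k}\hat g(y)\exp\Big(-\sum_j(1+iy_j)t_j\Big)\,dy.
\]
Write $\lambda_j=(1+iy_j)/\log R$ and $\lambda_j'=(1+iy_j')/\log R$. Then
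\[
\EE\nu=\iint\hat g(y)\hat g(y')\prod_pL_p\,dy\,dy',\qquad
L_p=\EE\prod_j\big(1-\one_{p\mid F_j}\,p^{-\lambda_j}\big)\big(1-\one_{p\mid F_j}\,p^{-\lambda_j'}\big).
\]
We compare $L_p$ with
\[
Z_p=\prod_j\frac{(1-p^{-1-\lambda_j})(1-p^{-1-\lambda_j'})}{1-p^{-1-\lambda_j-\lambda_j'}}.
\]
By \eqref{eq:conics}, $L_p/Z_p=1+O(p^{-2})$, uniformly when all the variables have non-negative real part. In that region $\prod_pL_p/Z_p$ is therefore bounded and continuous. Its value at the origin is $\mathfrak S$.

On the domain of integration,
\[
\prod_pZ_p=\prod_j\frac{\zeta(1+\lambda_j+\lambda_j')}{\zeta(1+\lambda_j)\,\zeta(1+\lambda_j')}\ll(\log R)^{3k}.
\]
By the decay of $\hat g$, we may thus restrict to $|y|,|y'|\le(\log R)^{1/2}$. There we use $\zeta(1+\lambda)\sim1/\lambda$, and we then restore the full range. This gives
\[
(\log R)^k\,\EE\nu\longrightarrow
\mathfrak S\iint\hat g(y)\hat g(y')\prod_j\frac{(1+iy_j)(1+iy_j')}{2+iy_j+iy_j'}\,dy\,dy'.
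\]
The double integral equals $\int_{[0,\infty)^k}(\partial_1\cdots\partial_kg)^2=\mathcal I_0$, as one sees by differentiating the formula for $g$, squaring and integrating. This proves the first assertion.

If $\rho(F_j(v))\ne0$, then $F_j(v)$ has no prime factor below $z$. Since $z>R$, only $d_j=1$ contributes to $\nu(v)$. We delete the other terms from $\nu$ and apply Proposition~\ref{prop:level} with $F=F_j$. The sum $\sum_i\gamma_i\sigma(f_i)$ is evaluated exactly as above, in $k-1$ variables. The function $g$ is now restricted to $t_j=0$, and $L_p$ is replaced by
\[
\Big(1-\frac1p\Big)^{-1}\EE\,\one_{p\nmid F_j}
\prod_{i\ne j}\big(1-\one_{p\mid F_i}\,p^{-\lambda_i}\big)\big(1-\one_{p\mid F_i}\,p^{-\lambda_i'}\big).
\]
Divide this by $Z_p$ with its $j$th factor omitted. By \eqref{eq:conics} the quotient is again $1+O(p^{-2})$, and the product of the quotients at the origin is again $\mathfrak S$. On $t_j=0$, the mixed derivative of $g$ in the other variables is $\pm\int\Psi\,dt_j$. Therefore
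\[
S_j=\frac{\mathfrak S\,\cM}{(\log R)^{k-1}}\big(\mathcal I_j+o(1)\big)+O\Big(\frac N{(\log N)^{k+1}}\Big).
\]
Lemma~\ref{lem:positive} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The constants $c_0$ and $\delta$ are absolute. So if $C$ is a large enough absolute constant and $k\ge e^{Cm}$, then Theorem~\ref{thm:maynard} applies and
\[
\frac{c_0\delta}2\,(\log k-2\log\log k-2)>m.
\]
By Lemma~\ref{lem:sums}, $\sum_{j=1}^kS_j\ge mS_0$ for large $X$.

Let $\mathcal V$ be the set of $v\in\ZZ^2$ with $w(v/X)\ne0$ at which at least $m$ of the $F_j(v)$ are prime. On the support of $w(v/X)$, the quantity $\sum_j\rho(F_j(v))-(m-1)$ is at most $k$, and it is at most $0$ outside $\mathcal V$. Hence
\[
k\sum_{v\in\mathcal V}\nu(v)\,w(v/X)\ge\sum_{j=1}^kS_j-(m-1)S_0\ge S_0\gg\frac N{(\log N)^k}.
\]
Expanding $\nu^2$ into sieve conditions and using Poisson summation gives
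\[
\sum_v\nu(v)^2w(v/X)\ll N\sum_{d\le R^4}\frac{\tau(d)^{4k+1}}d\ll N(\log N)^{O_k(1)}.
\]
By the Cauchy--Schwarz inequality, $\#\mathcal V\gg N(\log N)^{-c}$ with $c$ depending only on $k$.
\end{proof}

\section{Local conditions}\label{sec:local}

To deduce the remaining theorems we need a supply of admissible tuples. Fix $m$, let $k=\lceil e^{Cm}\rceil$, and let $\Pi_k$ be the product of the primes $p\le2k$.

\begin{lemma}\label{lem:local}
Let $F_1,\dots,F_k\in\ZZ[x,y]$ be quadratic polynomials, each with coprime coefficients. Then every fixed prime divisor of $F_1\cdots F_k$ divides $\Pi_k$.
\end{lemma}

\begin{proof}
Each $F_j$ has at most $2p$ zeros modulo $p$, and $2kp<p^2$ when $p>2k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gaps}]
Put $F_j(x,y)=F(x+j\Pi_k,y)$ for $1\le j\le k$. These shifted forms have the same quadratic part and different centres $v_0$, so no two are proportional. None has a fixed prime divisor, so each has coprime coefficients. Modulo a prime dividing $\Pi_k$ they all agree with $F$, so such a prime is not a fixed divisor of their product. By Lemma~\ref{lem:local} the tuple is admissible. Theorem~\ref{thm:main} gives the result with $H=k\Pi_k$.
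\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proportion}]
We follow the counting argument of \cite[Theorem 1.2]{Maynard}. Let $\mathcal G$ be the set of shifted forms with positive definite quadratic part, coprime coefficients, and constant term coprime to $\Pi_k$. Let $\mathcal G(T)$ consist of those whose coefficients are at most $T$ in absolute value. The equation $A=0$ defines a hypersurface in the space of coefficients, and the remaining conditions hold with positive density. So $\#\mathcal G(T)\gg T^6$.

Distinct members of $\mathcal G$ are not proportional. Evaluating at the origin and using Lemma~\ref{lem:local}, we see that any $k$ of them form an admissible tuple.

Call a set of $m$ polynomials \emph{good} if they are simultaneously prime on a Zariski dense subset of $\ZZ^2$. A plane curve contains $O(X)$ integer points with $|v|\le X$. So by Theorem~\ref{thm:main}, every $k$-element subset of $\mathcal G(T)$ contains a good $m$-element subset. By double counting, the good sets make up a proportion at least $1/\binom km$ of all $m$-element subsets of $\mathcal G(T)$. Their number is therefore $\gg_mT^{6m}$.
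\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:soddy}]
Choose five mutually tangent spheres in the packing, with curvatures $b_1,\dots,b_5$ and $b_1,b_2>0$. Put $s=b_1+b_2$. Soddy's relation $(\sum b_i)^2=3\sum b_i^2$ (see \cite{Kontorovich}) can be written as
\begin{equation}\label{eq:soddy}
3b_1b_2=s^2-s(b_3+b_4+b_5)+b_3^2+b_4^2+b_5^2-b_3b_4-b_3b_5-b_4b_5.
\end{equation}
The relation also shows that, for any four mutually tangent spheres, the curvatures of the two completions add up to the sum of the four curvatures. Thus every curvature in the packing is an integer combination of the $b_i$, and so $\gcd(b_1,\dots,b_5)=1$.

An inversion at the point where the first two spheres touch turns them into parallel planes. The spheres of the packing tangent to both become a hexagonal array of equal spheres. Index this array by $\ZZ^2$, so that the other three chosen spheres have indices $(0,0)$, $(1,0)$ and $(0,1)$. Then the sphere with index $(x,y)$ has curvature
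\[
F(x,y)=s(x^2+xy+y^2)+(b_4-b_3-s)x+(b_5-b_3-s)y+b_3.
\]
Indeed, this is correct at the three given indices. It also satisfies the rule for completions, which reads $F(v)+F(v+u+u')=s+F(v+u)+F(v+u')$ whenever $0,u,u'$ are mutually adjacent.

Completing the square and using \eqref{eq:soddy} shows that $F$ has the shape \eqref{eq:shifted} with $A=-b_1b_2/s\ne0$. Suppose that a prime $p$ divides the values of $F$ at $(0,0)$, $(1,0)$, $(0,1)$ and $(1,1)$. Then $p$ divides $b_3$, $b_4$, $b_5$ and $s$, so \eqref{eq:soddy} gives $p^2\mid3b_1b_2$. Hence $p$ divides one of $b_1,b_2$, and therefore both. This contradicts primitivity.

So $F$ is a shifted form with no fixed prime divisor, and Theorem~\ref{thm:gaps} applies. The spheres with indices $(x+1,y),\dots,(x+H,y)$ are successively tangent. As $|(x,y)|\to\infty$ their curvatures are positive, and the ratios of these curvatures tend to $1$.
\end{proof}

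\end{document}
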